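\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\Sb}{{\mathbb S}}
\newcommand{\ii}{{\bf i}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\PSL}{\mathop{\rm PSL}\nolimits}
\newcommand{\dimH}{\dim_{\rm H}}
\newcommand{\dimB}{\overline{\dim}_{\rm B}}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Orbit closures in infinite volume]{Closures of double cosets of Fuchsian groups and of geodesic planes in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

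\begin{abstract}
For non-elementary convex cocompact Fuchsian groups $\Gamma_1,\Gamma_2$ with limit sets $\Lambda_1,\Lambda_2$ we study the closure of a double coset $\Gamma_1g\Gamma_2$ in $\PSL_2(\R)$. Neither group is assumed to be a lattice. We show that Ratner's dichotomy holds as soon as $\Lambda_1\cap g\Lambda_2$ has positive upper box dimension: either (i) the double coset is dense in $\{h:\Lambda_1\cap h\Lambda_2\neq\emptyset\}$, or (ii) it is discrete, and the dimension of $\Lambda_1\cap g\Lambda_2$ equals the critical exponent of $\Gamma_1\cap g\Gamma_2g^{-1}$. The same proof gives the corresponding dichotomy for geodesic planes in hyperbolic $3$-manifolds, without any acylindricity assumption. The recurrence of horocycles at all scales, on which earlier results in infinite volume depend, is replaced by positivity of entropy.
\end{abstract}

\maketitle

\section{Introduction}

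Let $H=\PSL_2(\R)$, and let $\Gamma_1,\Gamma_2$ be non-elementary discrete subgroups of $H$ with {\it limit sets} $\Lambda_1,\Lambda_2$ in the circle $\Sb=\R\cup\{\infty\}$. The group $\Gamma_1\times\Gamma_2$ acts on $H$ by left and right translations, and its orbits are the {\it double cosets} $\Gamma_1g\Gamma_2$. This action is properly discontinuous outside the closed set
$$\cI=\{g\in H:\ \Lambda_1\cap g\Lambda_2\neq\emptyset\}.$$

There is a parallel situation in dimension three. Let $\Gamma$ be a discrete subgroup of $\PSL_2(\C)$ which is {\it Zariski dense}, i.e. whose limit set $\Lambda$ is not contained in a circle. Then $\Gamma$ acts on the space $\PSL_2(\C)/H$ of oriented circles in the Riemann sphere. The orbit $\Gamma C$ of a circle $C$ corresponds to an immersed {\it geodesic plane} in $M=\Gamma\backslash{\mathbb H}^3$. We say that $C$ {\it separates} $\Lambda$ if both open discs bounded by $C$ meet $\Lambda$. This means that the plane enters the interior of the convex core of $M$.

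A discrete group is called {\it convex cocompact} if it acts cocompactly on the convex hull of its limit set. We write $\delta(\Delta)$ for the {\it critical exponent} of a discrete group $\Delta$, and $\dimH$, $\dimB$ for the Hausdorff dimension and the upper box dimension. In both situations the problem is to describe the closure of a given orbit. The answer is known in the following cases.

\medskip

{\bf Example 1.} If $\Gamma_1$, $\Gamma_2$ and $\Gamma$ are lattices, every orbit is either closed and discrete, or dense. This was proved by Ratner \cite{R2}, and for circles also by Shah \cite{Sh}.

\medskip

{\bf Example 2.} If only $\Gamma_1$ is a lattice, every double coset is still closed or dense, by a theorem of Benoist and Quint \cite{BQ}. For cocompact $\Gamma_1$ an elementary proof was found by Benoist and Oh \cite{BO1}. Here $\Lambda_1\cap g\Lambda_2=g\Lambda_2$ for every $g$.

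\medskip

{\bf Example 3.} If $M$ is convex cocompact and acylindrical, McMullen, Mohammadi and Oh \cite{MMO1}, \cite{MMO2} proved that every geodesic plane is closed or dense in the interior of the convex core. Extensions to some manifolds with cusps and to higher dimensions are given in \cite{BO2} and \cite{LO}. Acylindricity is used to show that for every separating circle $C$ the set $C\cap\Lambda$ contains a uniformly perfect Cantor set. Horocycles then return to a compact set at {\it every} scale, and the dynamical argument rests on this property.

\medskip

{\bf Example 4.} Without acylindricity the dichotomy is false. There are quasi-Fuchsian manifolds containing geodesic planes with fractal closures \cite{MMO1}. Likewise, when $\Gamma_1$ and $\Gamma_2$ have infinite covolume, a double coset in $\cI$ can be neither discrete nor dense (see Sect. 7.3).

\medskip

We are not aware of a description of the closures of individual double cosets when both groups have infinite covolume. The difficulty, which is also present for manifolds that are not acylindrical, is that the sets $\Lambda_1\cap g\Lambda_2$ and $C\cap\Lambda$ are slices of fractals. Little is known about their fine structure for a prescribed $g$ or $C$.

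In this paper we show that no information on the fine structure is needed. The dichotomy holds whenever the slice has positive dimension. Set
$$\cP=\{g\in H:\ \dimB(\Lambda_1\cap g\Lambda_2)>0\}.$$

\begin{thm}
Let $\Gamma_1,\Gamma_2$ be non-elementary convex cocompact subgroups of $H$, and let $g\in\cP$. Then one of the following holds:

{\rm (a)} $\Gamma_1g\Gamma_2$ is dense in $\cI$;

{\rm (b)} $\Gamma_1g\Gamma_2$ is discrete and closed in $\cP$, the group $\Gamma_1\cap g\Gamma_2g^{-1}$ is non-elementary, and
$$\dimH(\Lambda_1\cap g\Lambda_2)=\dimB(\Lambda_1\cap g\Lambda_2)=\delta(\Gamma_1\cap g\Gamma_2g^{-1}).$$
Case {\rm (b)} occurs for at most countably many $g$.
\end{thm}

When $\delta(\Gamma_1)+\delta(\Gamma_2)>1$, the set $\cP$ is uncountable by Marstrand's slicing theorem \cite{Ma}. When $\Gamma_1$ is cocompact, $\cP=H$ and we recover the theorem of \cite{BO1}. For circles we obtain the following.

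\begin{thm}
Let $\Gamma$ be a Zariski dense convex cocompact subgroup of $\PSL_2(\C)$. Let $\cP_\Gamma$ be the set of oriented circles $C$ which separate $\Lambda$ and satisfy $\dimB(C\cap\Lambda)>0$. For every $C\in\cP_\Gamma$ one of the following holds:

{\rm (a)} $\Gamma C$ is dense in the set of all oriented circles meeting $\Lambda$;

{\rm (b)} $\Gamma C$ is discrete and closed in $\cP_\Gamma$, the stabilizer $\Gamma_C$ of $C$ is non-elementary, and
$$\dimH(C\cap\Lambda)=\dimB(C\cap\Lambda)=\delta(\Gamma_C).$$
Case {\rm (b)} occurs for at most countably many $C$.
\end{thm}

This applies, for instance, to all Zariski dense Schottky and quasi-Fuchsian groups. For acylindrical $M$ every separating circle lies in $\cP_\Gamma$, by the geometric result of \cite{MMO2} quoted in Example 3. The dichotomy also has a version with no finiteness assumption on $\Gamma$.

\begin{thm}
Let $\Gamma$ be any Zariski dense discrete subgroup of $\PSL_2(\C)$, and let $C$ be an oriented circle separating $\Lambda$. Assume that the points of $C$ which are endpoints of geodesic rays with bounded projection to $M$ form a set of positive Hausdorff dimension. Then either $\Gamma C$ is dense in the set of oriented circles meeting $\Lambda$, or $\Gamma C$ is discrete and $\Gamma_C$ is non-elementary.
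\end{thm}

Positive dimension is a much weaker property than the one used in Example 3. For instance, the numbers in $[0,1]$ whose binary digits vanish at all positions that are not square-free form a set of positive dimension. Neither this set nor any limit of its magnifications contains a uniformly perfect Cantor set.

The three theorems are deduced in Sect. 7 from Theorem 4, which is stated in Sect. 2 and proved in Sect. 6. The overall scheme is that of \cite{MMO1}, \cite{MMO2}, \cite{BO1} and goes back to Margulis. One first finds additional invariance of a horocycle closure (Sect. 4), and then uses nearby points of the orbit closure to produce half of a horosphere (Sect. 5). We work with typical points of an invariant measure instead of minimal sets. The measure is obtained by magnifying the slice, as in Furstenberg's construction of CP-processes \cite{Fu} (Sect. 3 and the Appendix).

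Two devices come from measure rigidity. The combination of Lusin's theorem with polynomial divergence is due to Ratner \cite{R1}. The use of a maximal inequality, together with the geodesic flow, to reach a scale at which a horocycle does return is taken from the low entropy method of Lindenstrauss \cite{Li}. That method requires two nearby horocycles to return to a good set simultaneously, which we cannot ensure. We apply Lusin's theorem to the map that sends a point to the closure of its horocycle, and then the return of only one of the two horocycles is enough (Lemma 4).

\section{Homogeneous spaces -- notation and assumptions}

The two situations will be treated together. Throughout Sects. 2--6 we make one of the following {\bf Standing Assumptions}:

\medskip

(I) $\K=\R\times\R$, $\ii=(1,-1)$, $G=H\times H$ and $\Gamma=\Gamma_1\times\Gamma_2$, where $\Gamma_1,\Gamma_2$ are non-elementary discrete subgroups of $H$. We set $\Lambda=\Lambda_1\times\Lambda_2\subset\Sb\times\Sb$, and we embed $\R$, $\Sb$ and $H$ diagonally.

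\medskip

(II) $\K=\C$, $\ii=\sqrt{-1}$, $G=\PSL_2(\C)$, and $\Gamma$ is a Zariski dense discrete subgroup of $G$ with limit set $\Lambda$.

\medskip

In both cases $G$ is the quotient of ${\rm SL}_2(\K)$ by its centre. Its Lie algebra is ${\mathfrak h}\oplus\ii{\mathfrak h}$, where ${\mathfrak h}={\mathfrak{sl}}_2(\R)$. For $\zeta=r+\ii v\in\K$ with $r,v\in\R$ put $\Im\zeta=v$, and let $\K_\pm=\{\zeta:\pm\Im\zeta>0\}$. Introduce the elements
$$n(\zeta)=\begin{pmatrix}1&\zeta\\0&1\end{pmatrix},\quad n^-(\zeta)=\begin{pmatrix}1&0\\ \zeta&1\end{pmatrix},\quad a_t=\begin{pmatrix}e^{-t/2}&0\\0&e^{t/2}\end{pmatrix},\quad u_r=n(r),$$
where $\zeta\in\K$ and $r,t\in\R$. They form subgroups denoted by $N$, $N^-$, $A$ and $U$, respectively. Set $a=a_{\log2}$. We have
\begin{equation}\label{eq:2.1}
n(\zeta)a_t=a_t\,n(e^t\zeta),\qquad n^-(\zeta)a_t=a_t\,n^-(e^{-t}\zeta).
\end{equation}
The geodesic $t\mapsto gn(\zeta)a_t$ goes from $g(\infty)$ to $g(\zeta)$. In case (I) this is understood in each factor.

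For $x=\Gamma g\in\Gamma\backslash G$ define
$$F(x)=\{s\in\Sb:\ g(s)\in\Lambda\},\qquad \Delta_x=H\cap g^{-1}\Gamma g,\qquad Y(x)=\overline{xU}.$$
Then $F(xh)=h^{-1}F(x)$ and $\Delta_{xh}=h^{-1}\Delta_xh$ for $h\in H$. The set
$$\cF=\{x\in\Gamma\backslash G:\ F(x)\neq\emptyset\}$$
is closed and $H$-invariant.

We call $x=\Gamma g$ {\it two-sided} if both $g(\K_+)$ and $g(\K_-)$ meet $\Lambda$. In case (II) this depends only on $xH$, and it means that the circle $g(\Sb)$ separates $\Lambda$. In case (I) every $x$ with infinite $F(x)$ is two-sided. Indeed, if $s\neq s'$ are finite points of $F(x)$, then $g^{-1}\Lambda$ contains $(s,s')$ and $(s',s)$.

Given a compact set $K\subset\Gamma\backslash G$, let
$$E_K(x)=\{r\in[0,1):\ xu_ra_t\in K\ \mbox{ for all }t\geq0\}.$$
This is a subset of $F(x)$. Put
$$\beta(x)=\sup\{\dimB E_K(xh):\ h\in H,\ K\mbox{ compact}\}.$$

Let $X\subset\Gamma\backslash G$ be closed and $H$-invariant. A point $x\in X$ will be called {\it isolated} in $X$ if $x\exp(\ii w)\notin X$ for all sufficiently small $w\in{\mathfrak h}\setminus\{0\}$. The map $w\mapsto g\exp(\ii w)H$ is a local chart of $G/H$. Hence $x=\Gamma g$ is isolated in $X$ exactly when $gH$ is an isolated point of the closed $\Gamma$-invariant subset of $G/H$ corresponding to $X$. In particular, the isolated points form an $H$-invariant open subset of $X$, and all isolated points of $\overline{x_0H}$ belong to $x_0H$.

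Our main result is the following.

\begin{thm}
Under the Standing Assumptions, let $x_0\in\Gamma\backslash G$ be two-sided with $\beta(x_0)>0$, and let $X=\overline{x_0H}$. If $X\neq\cF$, then:

{\rm (a)} $x_0$ is isolated in $X$;

{\rm (b)} $\Delta_{x_0}$ is non-elementary and $\delta(\Delta_{x_0})\geq\beta(x_0)$;

{\rm (c)} every two-sided point $x\in X$ with $\beta(x)>0$ belongs to $x_0H$.
\end{thm}

Note that $X\subset\cF$, since $F(x_0)\neq\emptyset$. Apart from basic ergodic theory, the proof uses three known results.

\medskip

(K1) ({\it Density of horospheres}, \cite{Da}, \cite{Fe}.) Let $\Gamma'$ be a non-elementary discrete subgroup of $\PSL_2(\R)$, or a Zariski dense discrete subgroup of $\PSL_2(\C)$. Let $N'$ be the upper unipotent subgroup of the ambient group. If $g(\infty)$ is a conical limit point of $\Gamma'$, then $\Gamma'gN'$ is dense in the set of all $g'$ such that $g'(\infty)$ is a limit point of $\Gamma'$.

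\medskip

(K2) (\cite{BJ}.) The conical limit set of a non-elementary discrete subgroup $\Delta$ of $H$ has Hausdorff dimension $\delta(\Delta)$.

\medskip

(K3) (\cite[Theorems 6.3 and 7.6]{EL}.) Let $m$ be an $a$-invariant ergodic probability measure on $\Gamma\backslash G$, and let $W=N$ or $W=N^-$. The entropy $h_m(a)$ vanishes if and only if the leafwise measures of $m$ along $W$ are trivial, that is, if and only if some Borel set of full measure meets each $W$-orbit in at most one point.

\medskip

The next two lemmas describe how density will be obtained. Statements of this kind are used in \cite{MMO1}, \cite{MMO2}. In both, $X$ is any closed $H$-invariant subset of $\Gamma\backslash G$, and the signs are to be read consistently.

\begin{lem}
Let $y=\Gamma g$. If $y\,n(\K_\pm)\subset X$ and $g(\K_\pm)$ meets $\Lambda$, then $X\supset\cF$.
\end{lem}

\begin{proof}
Fixed points of loxodromic elements (pairs of such points in case (I)) are dense in $\Lambda$. Choose $\zeta\in\K_\pm$ such that $g(\zeta)$ is one of them. Then $z=yn(\zeta)$ has a bounded forward $A$-orbit. Let $z'=\Gamma g'$ be a limit point of $za_t$ as $t\to+\infty$. The whole orbit $z'A$ is bounded, so $g'(\infty)$ is a conical limit point (in each factor in case (I)).

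For $\zeta'\in\K$ and large $t$ we have
$$za_tn(\zeta')=y\,n(\zeta+e^{-t}\zeta')a_t\in X.$$
Hence $z'N\subset X$. By (K1), applied to each factor in case (I), $X$ contains every $\Gamma g''$ with $g''(\infty)\in\Lambda$. The $H$-orbits of these points fill $\cF$.
\end{proof}

\begin{lem}
If $Y(y)\supset yA$ and $yn(\ii v)\in X$ for some real $v$ with $\pm v>0$, then $y\,n(\K_\pm)\subset X$.
\end{lem}

\begin{proof}
Since $n(\ii v)$ commutes with $U$, we have $Y(y)n(\ii v)\subset X$. Therefore $X$ contains $ya_tn(\ii v)a_{-t}u_r=y\,n(r+\ii e^{-t}v)$ for all $r,t\in\R$.
\end{proof}

\section{An invariant measure and returns of horocycles}

From now on {\bf we fix $x_0$ and $X=\overline{x_0H}$ as in Theorem 4, and a number $\alpha$ with $0<\alpha<\beta(x_0)$}.

Give the space of non-empty closed subsets of $\Sb$ the Hausdorff metric. Let $\tX$ be the closure of the set of pairs $(x,F(x))$ with $x\in x_0H$. The group $H$ acts continuously on $\tX$ by $(x,F)h=(xh,h^{-1}F)$. Since $\Lambda$ is closed, $F\subset F(x)$ for every $(x,F)\in\tX$. The second coordinate is needed only to deal with planes that support the convex core, in Step 1 of Sect. 6.

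The hypothesis on $\beta(x_0)$ enters through the next proposition, which is proved in the Appendix.

\begin{prop}
There exist a compact metric space $Z$, a homeomorphism $S$ of $Z$, an $S$-invariant ergodic probability measure $\mu$, and a continuous map $p\mapsto(\pi(p),F_p)$ from $Z$ to $\tX$ with $\pi(Sp)=\pi(p)a$. There exist also $\sigma$-algebras $\cA_0\supset\cA_1\supset\cdots$ of Borel subsets of $Z$ and a measurable family of probability measures $\nu_p$ on $[-1,1]$ such that:

{\rm (a)} for every Borel set $B\subset X$ and every $j\geq0$, almost everywhere we have
\begin{equation}\label{eq:3.1}
{\mathbb E}_\mu\big({\bf 1}_B\circ\pi\,\big|\,\cA_j\big)(p)=\nu_{S^{-j}p}\{\rho:\ \pi(p)u_{2^j\rho}\in B\};
\end{equation}

{\rm (b)} for almost every $p$, the measure $\nu_p$ vanishes on sets of Hausdorff dimension less than $\alpha$, and gives positive mass to $(0,\epsilon)$ and to $(-\epsilon,0)$ for every $\epsilon>0$;

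{\rm (c)} for almost every $p$ we have $\nu_p(F_p)=1$.
\end{prop}

In particular $\nu_p$ has no atoms. Set $m=\pi_*\mu$. This is an $a$-invariant ergodic probability measure with compact support in $X$. By (\ref{eq:3.1}) with $j=0$,
\begin{equation}\label{eq:3.2}
m(B)=1\quad\Longrightarrow\quad\pi(p)u_\rho\in B\ \mbox{ for $\mu$-a.e. $p$ and $\nu_p$-a.e. $\rho$.}
\end{equation}

Endow the space of closed subsets of $X$ with the Fell topology, which is compact and metrizable. Recall that if $Y_n\to Y$ in this topology, $y_n\in Y_n$ and $y_n\to y$, then $y\in Y$. The map $x\mapsto Y(x)$ is Borel, because $\{x:Y(x)\cap O\neq\emptyset\}$ is open for every open set $O$.

\begin{lem}
Let $B\subset X$ be a Borel set with $m(B)=1$. There exist a compact set $Q\subset B$, a measurable set $R\subset\pi^{-1}(Q)$ and a number $\eta>0$ such that:

{\rm (a)} $m(Q)\geq0.99$, $\mu(R)\geq0.96$, and the restriction of $x\mapsto Y(x)$ to $Q$ is continuous;

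{\rm (b)} if $j\geq0$, $p\in R$ and $S^{-j}p\in R$, then for any $\rho_1,\rho_2\in\R$ there is $\rho\in[-1,1]$ with
$$|\rho-\rho_1|\geq\eta,\qquad|\rho-\rho_2|\geq\eta,\qquad\pi(p)u_{2^j\rho}\in Q.$$
\end{lem}

\begin{proof}
Choose $Q$ by Lusin's theorem. Let $R$ be the set of $p\in\pi^{-1}(Q)$ such that
$$\nu_{S^{-j}p}\{\rho:\ \pi(p)u_{2^j\rho}\in Q\}>\frac12\quad\mbox{for all }j\geq0,$$
and such that $\nu_p(I)\leq1/4$ for every interval $I$ of length $2\eta$. By (\ref{eq:3.1}) and Doob's maximal inequality, the first condition fails on a set of measure at most $2m(X\setminus Q)\leq0.02$. Since $\nu_p$ has no atoms, the second fails on a set of measure at most $0.01$ if $\eta$ is small. This gives (a).

In (b), the two excluded intervals have total $\nu_{S^{-j}p}$-mass at most $1/2$, while the set of $\rho$ giving a return to $Q$ has mass greater than $1/2$.
\end{proof}

\begin{lem}
Let $Q$ be as in Lemma $3$, and let $x_n,x_n'\in Q$ be two sequences with the same limit. Assume that $y_n\in x_nU\cap Q$ and $y_n'\in x_n'U$ converge to $y$ and $y'$, respectively. Then $y'\in Y(y)$.
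\end{lem}

\begin{proof}
We have $Y(y_n)=Y(x_n)$. By continuity on $Q$,
$$Y(y)=\lim Y(y_n)=\lim Y(x_n)=\lim Y(x_n').$$
Since $y_n'\in Y(x_n')$, the last limit contains $y'$.
\end{proof}

Observe that the points $y_n'$ are not required to lie in $Q$.

Once $Q$ and $R$ have been chosen, we call $x\in X$ {\it regular} if $\{k\geq0:xa^k\in Q\}$ has density $m(Q)$. We call $p\in Z$ {\it regular} if the following hold: both sets $\{k\geq0:S^{\pm k}p\in R\}$ have density $\mu(R)$; the measure $\nu_p$ satisfies Proposition 1(b); the point $\pi(p)$ is regular; and $\pi(p)u_\rho$ is regular for $\nu_p$-almost every $\rho$. By Birkhoff's theorem and (\ref{eq:3.2}), almost every $p$ is regular.

\section{Divergence of horocycles -- the case when both points are typical}

In this section we find additional invariance of typical horocycle closures.

\begin{thm}
At least one of the following holds:

{\rm (i)} for $m$-almost every $x$, the set $Y(x)$ contains $x\,n(\K_+)$ or $x\,n(\K_-)$;

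{\rm (ii)} for $m$-almost every $x$, the set $Y(x)$ contains $xA$.
\end{thm}

\begin{proof}
Define
$$P(x)=\{v\in\R:\ xn(\ii v)\in Y(x)\},\qquad\Sigma(x)=\{t\in\R:\ xa_t\in Y(x)\}.$$
If $\ell\in G$ normalizes $U$, then $Y(x\ell)=Y(x)\ell$, so $x\ell\in Y(x)$ is equivalent to $Y(x)\ell\subset Y(x)$. Thus $P(x)$ and $\Sigma(x)$ are closed subsemigroups of $\R$ containing $0$. By (\ref{eq:2.1}),
$$P(xa)=2P(x),\qquad\Sigma(xa)=\Sigma(x).$$
For a compact interval $I$, the condition $P(x)\cap I\neq\emptyset$ is a closed condition on the pair $(x,Y(x))$, so it defines a Borel set of points $x$. The same is true for $\Sigma(x)$. By ergodicity, $\Sigma(x)$ is almost everywhere equal to a fixed closed semigroup $\Sigma$.

The functions $f_\pm(x)=\inf\{v>0:\pm v\in P(x)\}$ satisfy $f_\pm(xa)=2f_\pm(x)$. By Poincar\'e recurrence, almost everywhere they take only the values $0$ and $\infty$. If $f_\pm(x)=0$, the closed semigroup $P(x)$ contains the corresponding half-line, and $Y(x)\supset x\,n(\K_\pm)$. Hence, by ergodicity, either (i) holds or $P(x)=\{0\}$ almost everywhere. We assume the latter and prove that $\Sigma=\R$, which is (ii).

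Apply Lemma 3 to a Borel set $B$ of full measure on which $P(x)=\{0\}$ and $\Sigma(x)=\Sigma$. By (\ref{eq:3.2}), every Borel set of full $m$-measure contains two distinct points of the same $U$-orbit. So (K3) with $W=N$ gives $h_m(a)>0$. The image under $\pi$ of the set of regular points contains a $\sigma$-compact set of full $m$-measure. By (K3) with $W=N^-$, there are a regular $p\in Z$ and a regular $x'\in X$ such that
$$x'=x\,n^-(\zeta),\qquad x=\pi(p),\qquad\zeta\neq0.$$

{\bf Case 1. $\Im\zeta\neq0$.} The integers $j\geq0$ with
$$S^jp\in R,\qquad S^{2j}p\in R,\qquad x'a^{2j}\in Q$$
have lower density at least $1-0.04-0.08-0.02>0$. For each of them, Lemma 3(b) applied to $S^{2j}p$ gives $\rho_j$ with $\eta\leq|\rho_j|\leq1$ such that
$$y_j=xa^{2j}u_{r_j}\in Q,\qquad r_j=2^j\rho_j.$$
By (\ref{eq:2.1}) we have $x'a^{2j}=xa^{2j}n^-(4^{-j}\zeta)$, and therefore
$$x'a^{2j}u_{r_j}=y_j\,u_{-r_j}n^-(4^{-j}\zeta)u_{r_j}=y_j\begin{pmatrix}1-2^{-j}\rho_j\zeta&-\rho_j^2\zeta\\4^{-j}\zeta&1+2^{-j}\rho_j\zeta\end{pmatrix}.$$
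Pass to a subsequence along which $\rho_j\to\rho\neq0$, $y_j\to y\in Q$ and $xa^{2j}$ converges. The points $xa^{2j}$ and $x'a^{2j}$ lie in $Q$ and have the same limit. Lemma 4 gives $y\,n(-\rho^2\zeta)\in Y(y)$. Since $Y(y)$ is $U$-invariant, $-\rho^2\Im\zeta\in P(y)$. This contradicts $y\in B$, so Case 1 does not occur.

\medskip

{\bf Case 2. $\zeta\in\R$.} Choose $\rho\neq0$ such that $|\rho\zeta|<1$ and $xu_\rho$ is regular. Put $\rho'=\rho/(1-\rho\zeta)$. Then
$$u_{-\rho}\,n^-(\zeta)\,u_{\rho'}=\begin{pmatrix}1-\rho\zeta&0\\ \zeta&(1-\rho\zeta)^{-1}\end{pmatrix},$$
and consequently
$$x'u_{\rho'}a^k=xu_\rho a^k\begin{pmatrix}1-\rho\zeta&0\\2^{-k}\zeta&(1-\rho\zeta)^{-1}\end{pmatrix}.$$
As $k\to\infty$, the last matrix tends to $a_t$ with $t=-2\log(1-\rho\zeta)$.

For infinitely many $k$ the three points $xa^k$, $x'a^k$ and $xu_\rho a^k$ lie in $Q$. Along a subsequence the first two have a common limit, and the third converges to some $y\in Q$. Since $xu_\rho a^k\in xa^kU$ and $x'u_{\rho'}a^k\in x'a^kU$, Lemma 4 gives $ya_t\in Y(y)$. Thus $t\in\Sigma(y)=\Sigma$.

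By Proposition 1(b), $\rho$ can be taken arbitrarily small and of either sign. So the closed semigroup $\Sigma$ contains arbitrarily small elements of both signs, and $\Sigma=\R$.
\end{proof}

\section{Divergence of horocycles -- the case when only one point is typical}

We now consider points $x\exp(\ii w)\in X$ about which nothing else is known. To an element $w=\left(\begin{smallmatrix}w_1&w_2\\w_3&-w_1\end{smallmatrix}\right)$ of ${\mathfrak h}$ attach the polynomial
$$q_w(s)=w_2+2w_1s-w_3s^2.$$
It is the vector field on $\R$ generated by $w$. The map $w\mapsto q_w$ is a linear isomorphism onto the real polynomials of degree at most two. If $q_w$ is a constant $v$, then $\exp(\ii w)=n(\ii v)$. For $h\in H$ we have
\begin{equation}\label{eq:5.1}
x\exp(\ii w)h=xh\exp(\ii h^{-1}wh),\qquad q_{h^{-1}wh}(s)=\frac{q_w(h(s))}{h'(s)}.
\end{equation}

The time at which the horocycles through $x$ and $x\exp(\ii w)$ separate depends on two parameters, the linear and the quadratic coefficient of $q_w$. The proof below treats at once the cases when either of them dominates.

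\begin{prop}
Assume that $m$-almost every point is not isolated in $X$, and let $B$ be a Borel set with $m(B)=1$. Then there is $y\in B$ such that $X$ contains $y\,n(\K_+)$ or $y\,n(\K_-)$.
\end{prop}

\begin{proof}
Since $Y(x)\subset X$ for $x\in X$, there is nothing to prove in case (i) of Theorem 5. In case (ii) we shrink $B$ so that every $y\in B$ is not isolated and satisfies $Y(y)\supset yA$. By Lemma 2 it is enough to find $y\in B$ and $v\neq0$ with $yn(\ii v)\in X$.

Take $Q$, $R$, $\eta$ from Lemma 3, and a regular $p$ with $x=\pi(p)\in B$. There are non-zero $w_n\to0$ with $x\exp(\ii w_n)\in X$. Write
$$q_{w_n}(s)=c_0+c_1s+c_2s^2,$$
where the coefficients depend on $n$ and tend to $0$. If $c_1=c_2=0$ for some $n$, take $y=x$ and $v=c_0$. So assume that $(c_1,c_2)\neq(0,0)$ for all $n$.

For an integer $k\geq0$ let $j(k)$ be the largest integer $j$ with
\begin{equation}\label{eq:5.2}
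2^j|c_1|\leq1,\qquad2^{k+2j}|c_2|\leq1.
\end{equation}
Put $J=j(0)$. Then $J\to\infty$ as $n\to\infty$. Directly from (\ref{eq:5.2}),
$$j(k)-1\leq j(k+2)\leq j(k+1)\leq j(k).$$
Hence $k\mapsto k+j(k)$ is non-decreasing and takes each value at most twice. Moreover, for $0\leq k\leq J$,
$$j(k)\geq\frac{J-1}{2},\qquad J\leq k+j(k)\leq2J.$$

Since $p$ is regular, for large $L$ there are at most $0.05L$ integers $l\in[0,L]$ with $S^{-l}p\notin R$. So for large $n$ at most $0.05J$ integers $k\in[0,J]$ satisfy $S^{-k}p\notin R$, and at most $0.2J$ satisfy $S^{-k-j(k)}p\notin R$. We can therefore choose $k=k_n\in[0,J]$ such that, with $j=j_n=j(k_n)$,
\begin{equation}\label{eq:5.3}
S^{-k}p\in R,\qquad S^{-k-j}p\in R.
\end{equation}
Note that $j_n\to\infty$.

Consider the polynomials
$$\varphi_n(\rho)=2^jc_1\,\rho+2^{k+2j}c_2\,\rho^2.$$
Both coefficients are at most $1$ in absolute value, and by the maximality of $j$ one of them is at least $1/4$ in absolute value. Along a subsequence $\varphi_n$ converges to a non-zero polynomial $\varphi$, which has at most two zeros. By (\ref{eq:5.3}) and Lemma 3(b), there is $\rho_n\in[-1,1]$ at distance at least $\eta$ from these zeros such that
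$$y_n=xh_n\in Q,\qquad h_n=a^{-k}u_{2^j\rho_n}.$$
Passing to a further subsequence, assume that $\rho_n\to\rho$ and $y_n\to y\in Q$.

We have $h_n(s)=2^k(s+2^j\rho_n)$. By (\ref{eq:5.1}), $X$ contains $y_n\exp(\ii w_n')$, where
$$q_{w_n'}(s)=2^{-k}c_0+\varphi_n(\rho_n+2^{-j}s).$$
These polynomials converge to the constant $v=\varphi(\rho)\neq0$. Hence $yn(\ii v)\in X$.
\end{proof}

Near an orbit with a large stabilizer no measure is needed, and one can also control the side on which the half-horosphere lies. The next lemma is a form of the isolation arguments of \cite{MMO1}, \cite{MMO2}.

\begin{lem}
Let $x\in X$ have a non-elementary stabilizer $\Delta_x$. Assume that $x\exp(\ii w_n)\in X$, where $w_n\neq0$, $w_n\to0$ and $w_n/\|w_n\|\to w$. If $\pm q_w(\xi)>0$ for some limit point $\xi\in\R$ of $\Delta_x$, then $y\,n(\K_\pm)\subset X$ for some $y\in xH$.
\end{lem}

\begin{proof}
Attracting fixed points of hyperbolic elements are dense in the limit set of $\Delta_x$. So we may assume that $\xi=h(0)$, where $h\in H$ and $ha_\tau h^{-1}\in\Delta_x$ for some $\tau>0$. The point $y=xh$ satisfies $ya_\tau=y$.

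By (\ref{eq:5.1}), $y\exp(\ii w_n')\in X$ with $q_{w_n'}(s)=c_0+c_1s+c_2s^2$, where the coefficients tend to $0$. Since $h'(0)>0$, we have $\pm c_0>0$ for large $n$. Right multiplication by $a_{k\tau}$ fixes $y$ and replaces this polynomial by
$$e^{k\tau}c_0+c_1s+e^{-k\tau}c_2s^2.$$
Choose an integer $k=k_n\geq0$ with $1\leq e^{k\tau}|c_0|<e^\tau$, and pass to the limit along a subsequence. We obtain $yn(\ii v)\in X$ with $\pm v>0$.

The point $h(\infty)$ is a conical limit point of $\Delta_x$. By (K1), the closure of $\Delta_xhU$ in $H$ contains $hA$. Hence $Y(y)\supset yA$, and Lemma 2 applies.
\end{proof}

\section{Proof of Theorem 4}

Assume that $X\neq\cF$. Since $X\subset\cF$, Lemma 1 gives:
\begin{equation}\label{eq:6.1}
\mbox{if }\ \Gamma g\,n(\K_\pm)\subset X,\ \mbox{ then }\ g(\K_\pm)\cap\Lambda=\emptyset.
\end{equation}

{\bf Step 1.} {\it Almost every point with respect to $m$ is two-sided.}

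By Proposition 1(b),(c), the set $F(\pi(p))\supset F_p$ is infinite for almost every $p$. This proves the claim in case (I).

In case (II) suppose that the claim fails. By ergodicity, for $m$-almost every $\Gamma g$ the circle $g(\Sb)$ does not separate $\Lambda$, and it contains infinitely many points of $\Lambda$. In the Klein model such a circle spans the plane of a two-dimensional face of the convex hull of $\Lambda$. A convex body in $\R^3$ has only countably many such faces. Thus $m$ is concentrated on countably many $H$-orbits, and by ergodicity on a single one. Here and in Step 2 we use the following.

\begin{lem}
If $m$ is concentrated on a single $H$-orbit, then for almost every $p$ the measure $\nu_p$ is concentrated on the conical limit set of $\Delta_{\pi(p)}$. This group is non-elementary, and its critical exponent is at least $\alpha$.
\end{lem}

\begin{proof}
Let $m(xH)=1$. The natural continuous bijection $\Delta_x\backslash H\to xH$ is a Borel isomorphism, so $m$ lifts to an $a$-invariant probability measure on $\Delta_x\backslash H$. By Poincar\'e recurrence in this space, for $m$-almost every $x'=xh$ the point $h(0)$ is a conical limit point of $\Delta_x$. Equivalently, $0$ is a conical limit point of $\Delta_{x'}$. For $x'=\pi(p)u_\rho$ this says that $\rho$ is a conical limit point of $\Delta_{\pi(p)}$. The first assertion now follows from (\ref{eq:3.2}). The second follows from Proposition 1(b) and (K2).
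\end{proof}

Fix a typical $p$ and put $x=\pi(p)=\Gamma g$. By Lemma 6 and Proposition 1(c), $F_p$ contains three distinct limit points $\xi_1,\xi_2,\xi_3\in\R$ of $\Delta_x$. The set $g^{-1}\Lambda$ misses one of the half-planes $\K_\pm$, say $\K_-$; the other case is symmetric. Since $\Gamma$ is Zariski dense, $g^{-1}\Lambda$ meets $\K_+$.

By the definition of $\tX$ there are $x_n\in x_0H$ with $x_n\to x$ and $F(x_n)\to F_p$. Multiplying $x_n$ by elements of $H$ which tend to the identity, we may assume that $x_n=x\exp(\ii w_n)$ with $w_n\to0$. Here $w_n\neq0$, because $x_n$ is two-sided and $x$ is not. Along a subsequence $w_n/\|w_n\|\to w\neq0$.

For $l=1,2,3$ choose $s_{n,l}\in F(x_n)$ with $s_{n,l}\to\xi_l$. The point $\exp(\ii w_n)(s_{n,l})$ belongs to $g^{-1}\Lambda$, so
$$0\leq\Im\big(\exp(\ii w_n)(s_{n,l})\big)=q_{w_n}(s_{n,l})+O(\|w_n\|^2).$$
It follows that $q_w(\xi_l)\geq0$ for $l=1,2,3$. As $q_w$ has at most two zeros, one of these values is positive. Lemma 5 gives $y\,n(\K_+)\subset X$ for some $y\in xH$. Since $H$ preserves the half-plane $\K_+$, this contradicts (\ref{eq:6.1}).

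\medskip

{\bf Step 2.} {\it Proof of} (a) {\it and} (b).

By ergodicity the set of isolated points of $X$ has $m$-measure $0$ or $1$. In the first case we apply Proposition 2 with $B$ the set of two-sided points of $X$, and obtain a contradiction with (\ref{eq:6.1}). So $m$-almost every point is isolated.

All isolated points lie in $x_0H$. Hence $x_0$ is isolated and $m(x_0H)=1$. By Lemma 6, $\Delta_{x_0}$ is non-elementary and $\delta(\Delta_{x_0})\geq\alpha$. Since $\alpha\in(0,\beta(x_0))$ was arbitrary, (b) follows.

\medskip

{\bf Step 3.} {\it Proof of} (c).

Let $x\in X$ be two-sided with $\beta(x)>0$. Then $F(x)$ is infinite, and all points of $xH$ are two-sided. Since $\overline{xH}\subset X$, we have $\overline{xH}\neq\cF$. Part (b), applied to $x$ in place of $x_0$, shows that $\Delta_x$ is non-elementary.

Suppose that $x$ is not isolated in $X$. Then there is a sequence $w_n$ as in Lemma 5. The non-zero polynomial $q_w$ cannot vanish at all finite limit points of $\Delta_x$, so Lemma 5 contradicts (\ref{eq:6.1}). Therefore $x$ is isolated in $X$, and $x\in x_0H$. This proves Theorem 4. \hfill\qed

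\section{Applications}

Assume first that $\Gamma$ is convex cocompact, which in case (I) means that both factors are. Let $x=\Gamma g$. The rays $t\mapsto gu_ra_t$, $t\geq0$, with $r\in F(x)\cap[0,1)$ start in a compact set and end in the limit set. So they stay at uniformly bounded distance from its convex hull, and $E_K(x)=F(x)\cap[0,1)$ for large $K$. Since $\Sb$ is covered by finitely many arcs $h([0,1))$ with $h\in H$, we get
$$\beta(x)=\dimB F(x).$$
The limit set of $\Delta_x$ is contained in $F(x)$. Hence, when Theorem 4(b) holds for $x$, (K2) gives
\begin{equation}\label{eq:7.1}
\delta(\Delta_x)\leq\dimH F(x)\leq\dimB F(x)=\beta(x)\leq\delta(\Delta_x).
\end{equation}

\subsection{Double cosets}
We prove Theorem 1. In case (I), the map $(g_1,g_2)H\mapsto g=g_1g_2^{-1}$ is a homeomorphism from $G/H$ onto $H$ which takes $\Gamma$-orbits to double cosets. For $x=\Gamma(g_1,g_2)$ we have
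$$F(x)=g_1^{-1}(\Lambda_1\cap g\Lambda_2),\qquad\Delta_x=g_1^{-1}(\Gamma_1\cap g\Gamma_2g^{-1})g_1.$$
Thus $\cF$ corresponds to $\cI$. The set $\cP$ corresponds to the points $x$ with $\beta(x)>0$, and all of these are two-sided. The dichotomy now follows from Theorem 4 and (\ref{eq:7.1}).

In case (b) of Theorem 1, $g$ conjugates a pair of non-commuting hyperbolic elements of $\Gamma_2$ to a pair of elements of $\Gamma_1$. The two pairs determine $g$, so there are only countably many such $g$. \hfill\qed

\medskip

In particular, if no non-elementary subgroup of $\Gamma_1$ is conjugate to a subgroup of $\Gamma_2$, then $\Gamma_1g\Gamma_2$ is dense in $\cI$ for every $g\in\cP$.

\subsection{Geodesic planes}
We prove Theorems 2 and 3. In case (II), the map $gH\mapsto C=g(\Sb)$ identifies $G/H$ with the space of oriented circles. For $x=\Gamma g$ we have $F(x)=g^{-1}(C\cap\Lambda)$ and $\Delta_x=g^{-1}\Gamma_Cg$, and $x$ is two-sided exactly when $C$ separates $\Lambda$. So the dichotomy in Theorem 2 follows from Theorem 4 and (\ref{eq:7.1}). In case (b) the circle $C$ passes through three fixed points of loxodromic elements of $\Gamma$, and there are only countably many such circles.

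Under the hypothesis of Theorem 3, let $K_1\subset K_2\subset\cdots$ be compact sets whose interiors cover $\Gamma\backslash G$. The endpoints of bounded rays lying on the arc $gh([0,1))$ form the set $\bigcup_n gh(E_{K_n}(xh))$. Hausdorff dimension is countably stable, so one of the sets $E_{K_n}(xh)$ has positive Hausdorff dimension. Hence $\beta(x)>0$, and Theorem 4 applies. \hfill\qed

\subsection{A double coset which is neither discrete nor dense}
We check that $\cP$ cannot be replaced by $\cI$ in Theorem 1. The example is modelled on the planes with fractal closure in \cite{MMO1}.

Let $\Gamma_1=\Gamma_2$ be a Schottky group with two generators and $\dimB\Lambda_1<1/2$. The geodesics coded by a Sturmian subshift in the two generators form a compact minimal $A$-invariant set $L\subset\Gamma_1\backslash H$ without periodic orbits. The subshift has only $n+1$ words of length $n$, so the set
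$$D=\{(f(0),f(\infty)):\ \Gamma_1f\in L\}$$
has Hausdorff dimension zero. The cross-ratios formed by a pair in $D$ and two other points of $\Lambda_1$ therefore fill a set of dimension less than $1$. Consequently there is $t>0$ such that
\begin{equation}\label{eq:7.2}
F\big((z a_t,z)\big)=\{0,\infty\}\quad\mbox{for all }z\in L.
\end{equation}

The set $X_L=\{(za_t,z):z\in L\}H$ is closed. To see this, let $(z_na_t,z_n)h_n$ converge. Since $L$ is $A$-invariant, we may assume that $h_n$ maps the point $\sqrt{-1}$ of the upper half-plane into the geodesic joining $-1$ and $1$, and that $z_n\to z\in L$. If $h_n$ were unbounded, then $1$ or $-1$ would belong to $F((za_t,z))$, contrary to (\ref{eq:7.2}). So $h_n$ is bounded and the limit lies in $X_L$.

The closed subset of $H$ corresponding to $X_L$ is the union of the double cosets of the elements $g=fa_tf^{-1}$ with $\Gamma_1f\in L$. It has Hausdorff dimension zero, whereas $\cI$ has dimension at least two. Hence $\Gamma_1g\Gamma_2$ is not dense in $\cI$. On the other hand, the axis of $g$ is a limit of other $\Gamma_1$-translates of itself, because $L$ is minimal and has no periodic orbits. So $g$ is a limit of conjugates $\gamma g\gamma^{-1}\neq g$ with $\gamma\in\Gamma_1$, and $\Gamma_1g\Gamma_2$ is not discrete.

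\section{Appendix: Proof of Proposition 1}

Replacing $x_0$ by a point of $x_0H$, we find a compact set $K$ such that, for infinitely many $n$, the set $E=E_K(x_0)$ meets at least $2^{\alpha n}$ of the intervals $[l2^{-n},(l+1)2^{-n})$. The set
$$\Omega=\{(x,F)\in\tX:\ 0\in F,\ \ xa_t\in K\mbox{ for all }t\geq0\}$$
is compact, and $\Omega a\subset\Omega$.

On $\tX\times\{0,1\}^{\Z}$ consider the homeomorphism $S(z,\omega)=(za,\sigma\omega)$, where $\sigma$ is the left shift. For $p=(z,\omega)$ define the continuous maps
$$\theta(p)=\sum_{j\geq1}\omega_j2^{-j},\qquad b(p)=zu_{-\theta(p)},\qquad\Phi(p)=\big(b(p),(\omega_j)_{j\leq0}\big).$$
Let $\cA$ be the $\sigma$-algebra generated by $\Phi$. From $\theta(Sp)=2\theta(p)-\omega_1$ and (\ref{eq:2.1}) we get $b(Sp)=b(p)\,a\,u_{\omega_1}$. Thus $\Phi(Sp)$ and $(\Phi(p),\omega_1)$ determine each other. By induction,
\begin{equation}\label{eq:8.1}
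S^{-k}\cA\ \mbox{ is generated by $\cA$ and }\omega_1,\ldots,\omega_k\qquad(k\geq1).
\end{equation}

\noindent{\it An invariant measure.}
For a probability measure $\lambda$ on the compact set $\Omega\times\{0,1\}^{\Z}$, let $e(\lambda)$ be the conditional entropy of $\omega_1$ given $\cA$, with logarithms to base $2$. Then
$$e(\lambda)=\inf_f\int-\log_2f(\Phi(p),\omega_1)\,d\lambda(p),$$
where $f$ runs over the positive continuous functions with $f(\cdot,0)+f(\cdot,1)=1$. As an infimum of continuous affine functions, $e$ is concave and upper semicontinuous.

For $n$ as above, choose one point $r\in E$ in each dyadic interval of length $2^{-n}$ that meets $E$. Put
$$p_r=\big((x_0,F(x_0))u_r,\ \omega(r)\big),$$
where $\omega_j(r)$ is the $j$-th binary digit of $r$ for $j\geq1$, and $\omega_j(r)=0$ for $j\leq0$. Since $E\subset F(x_0)$, we have $p_r\in\Omega\times\{0,1\}^{\Z}$. Let $\lambda_n$ be the uniform probability measure on these points.

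All the $p_r$ have the same image under $\Phi$. By (\ref{eq:8.1}), $e(S^k_*\lambda_n)$ is therefore the conditional entropy of $\omega_{k+1}$ given $\omega_1,\ldots,\omega_k$ under $\lambda_n$. The chain rule yields
$$\sum_{k=0}^{n-1}e(S_*^k\lambda_n)\geq\alpha n.$$
Hence any weak limit $\lambda$ of the measures $\frac1n\sum_{k<n}S_*^k\lambda_n$ is $S$-invariant and satisfies $e(\lambda)\geq\alpha$.

\medskip

\noindent{\it An ergodic measure.}
If $p=(z,\omega)$ and $p'=(z',\omega')$ have the same image under $\Phi$, then
\begin{equation}\label{eq:8.2}
z'=zu_\rho,\qquad\rho=\theta(p')-\theta(p)\in[-1,1].
\end{equation}
If both points lie in the support of $\lambda$, which is compact and $S$-invariant, it follows that the distance between $S^{-k}p$ and $S^{-k}p'$ tends to $0$ as $k\to\infty$. So the limits of backward Birkhoff averages of continuous functions are $\cA$-measurable. This means that $\cA$ contains the $S$-invariant sets modulo $\lambda$-null sets.

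Consequently $e(\lambda)$ is the average of $e$ over the ergodic components of $\lambda$. Choose a component $\mu$ with $e(\mu)\geq\alpha$. Let $Z$ be its support, and write $z=(\pi(p),F_p)$ for $p=(z,\omega)\in Z$.

\medskip

\noindent{\it Conditional measures.}
Let $\mu_p$ be the conditional measures of $\mu$ with respect to $\cA$, and let $\nu_p$ be the image of $\mu_p$ under $p'\mapsto\theta(p')-\theta(p)$. Put $\cA_j=S^j\cA$. By (\ref{eq:8.1}) this sequence is decreasing.

The conditional measure of $\mu$ at $p$ with respect to $\cA_j$ is $S^j_*\mu_{S^{-j}p}$. Together with (\ref{eq:8.2}) and the identity
$$\pi(S^{-j}p)u_\rho a^j=\pi(p)u_{2^j\rho},$$
this gives (a). In (\ref{eq:8.2}) we have $F_{p'}=F_p-\rho$, and $0\in F_{p'}$ because $z'\in\Omega$. This gives (c).

To prove (b), let $\iota(p)=-\log_2\mu_p\{p':\omega_1'=\omega_1\}$. By (\ref{eq:8.1}) and Birkhoff's theorem, for almost every $p$,
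$$-\frac1n\log_2\mu_p\{p':\ \omega_j'=\omega_j\mbox{ for }1\leq j\leq n\}=\frac1n\sum_{k=0}^{n-1}\iota(S^kp)\longrightarrow e(\mu)\geq\alpha.$$
Hence, for almost every $p$, the measure $\theta_*\mu_p$ has no atoms, and its local dimension along dyadic intervals is almost everywhere at least $\alpha$. By the mass distribution principle it vanishes on sets of Hausdorff dimension less than $\alpha$. The same holds for its translate $\nu_p$.

Finally, only countably many points of the support of $\theta_*\mu_p$ are isolated from one side in that support, and they form a $\theta_*\mu_p$-null set. So for $\mu$-almost every $p$ the point $\theta(p)$ lies in the support and is approached by it from both sides. This is the last assertion of (b). \hfill\qed

\end{document}
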